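\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Seg}{\mathcal{S}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\term}[1]{{\bf #1}}

\begin{document}

\title[Simplicial volume, Anosov Reeb flows and Birkhoff sections]{Simplicial volume and the entropy of Anosov Reeb flows and Birkhoff sections}
\author{Claude}
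\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the simplicial volume of a closed 3-manifold~$M$ carrying an Anosov Reeb flow is at most the contact volume times the square of the topological entropy.
The same argument applies to the Birkhoff sections of any Anosov flow on~$M$.
For an embedded section~$S$ with stretch factor~$\lambda$ it gives $\|M\|\le|\chi(S)|(\log\lambda)^2$, a quadratic counterpart of the Kojima--McShane inequality.
For skew Anosov flows on graph manifolds, we obtain similar bounds in terms of the Euler characteristics of the base orbifolds.
As an application, the monodromy of a geodesic divide of genus~$g$ satisfies $\log\lambda\ge1/\sqrt{70g}$, so it does not minimize the stretch factor when~$g$ is large.
\end{abstract}

\maketitle

\section{Introduction}

The topology of a closed manifold can prevent a geodesic flow from having both small volume and small entropy.
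Katok showed that on a surface~$\Sigma$ of genus at least two, the topological entropy~$h$ satisfies $h^2\,\Vol(\mathrm T^1\Sigma)\ge4\pi^2|\chi(\Sigma)|$~\cite{Katok}.
Gromov proved an inequality of this kind in every dimension, with the simplicial volume in place of the Euler characteristic~\cite{Gromov}, and Besson, Courtois and Gallot found its sharp form for hyperbolic manifolds~\cite{BCG}.

Geodesic flows are Reeb flows. For any contact form~$\alpha$ on a closed 3-manifold~$M$, with volume $\Vol(M,\alpha)=\int_M|\alpha\wedge d\alpha|$, the product $h^2\,\Vol(M,\alpha)$ is unchanged when~$\alpha$ is multiplied by a constant.
Abbondandolo, Alves, Sa\u{g}lam and Schlenk extended the bounds above to Finsler geodesic flows. They also showed that there is no such bound for general Reeb flows: on every closed contact manifold, the entropy can be made arbitrarily small while the volume is kept fixed~\cite{AASS}.

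Here we consider Reeb flows that are Anosov.
These exist on many hyperbolic 3-manifolds, by work of Foulon and Hasselblatt~\cite{FH} and of Marty~\cite{Marty}.
In that case there is no base surface on which to run the arguments just quoted.
Our main result is that the simplicial volume~$\|M\|$ of the 3-manifold itself gives a lower bound.

\begin{theorem}\label{T:reeb}
Let~$\alpha$ be a contact form on a closed 3-manifold~$M$ whose Reeb flow is Anosov, with topological entropy~$h$. Then
\[\|M\|\le h^2\,\Vol(M,\alpha).\]
\end{theorem}

If~$M$ is hyperbolic, its hyperbolic volume is therefore at most $v_3h^2\,\Vol(M,\alpha)$, where $v_3=1.0149\dots$ is the volume of the regular ideal tetrahedron.
Both sides are multiplicative under finite covers, so the linear dependence on~$\|M\|$ cannot be improved.
By the J\o rgensen--Thurston theorem~\cite{ThurstonNotes}, the hyperbolic manifolds that carry an Anosov Reeb flow with $h^2\,\Vol$ below a given bound are Dehn fillings of finitely many manifolds.

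Theorem~\ref{T:reeb} has a discrete version which needs no contact form.
Fried proved that every transitive Anosov flow in dimension three has a Birkhoff section~$S$, and that the first-return map is pseudo-Anosov~\cite{Fried}.
We attach to~$S$ a \term{weight}~$\kappa(S)$, which counts the prongs along the boundary with multiplicities. It equals~$|\chi(S)|$ when~$S$ is embedded. The definitions are in Section~\ref{S:defi}.

\begin{theorem}\label{T:birkhoff}
Let~$S$ be a Birkhoff section of an Anosov flow on a closed orientable 3-manifold~$M$, and let~$\lambda$ be the stretch factor of the first-return map. Then
\[\|M\|\le\kappa(S)\,(\log\lambda)^2.\]
In particular, $\|M\|\le|\chi(S)|\,(\log\lambda)^2$ if~$S$ is embedded.
\end{theorem}

The closest earlier result is due to Kojima and McShane, who bound the hyperbolic volume of $M\setminus\partial S$, and hence~$v_3\|M\|$, by $3\pi|\chi(S)|\log\lambda$~\cite{KM}.
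For the embedded sections in a given hyperbolic manifold, this gives a lower bound on~$\log\lambda$ of order~$|\chi(S)|^{-1}$. Theorem~\ref{T:birkhoff} gives the order~$|\chi(S)|^{-1/2}$.

We do not know the optimal constant in either theorem, but the one in Theorem~\ref{T:birkhoff} is within a factor~$4.4$ of it.
Indeed, the $6$-surgery on the figure-eight knot has simplicial volume~$1.265\dots$, and its Anosov flow has a Birkhoff section with $\kappa=6$ and $\lambda=\frac{3+\sqrt5}2$, for which the bound is~$5.557\dots$

The simplicial volume vanishes on graph manifolds, among which we count Seifert manifolds.
For those we obtain a bound of Katok's type.
It holds for \term{skew} Anosov flows, a class that contains all Anosov Reeb flows~\cite{Barbot2}.

\begin{theorem}\label{T:graph}
Let~$M$ be a closed orientable graph manifold with a skew Anosov flow. Let $\OO_1,\dots,\OO_r$ be the hyperbolic base orbifolds of its Seifert pieces.
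Then Theorems~\ref{T:reeb} and~\ref{T:birkhoff} hold for this flow with~$\|M\|$ replaced by~$6\sum_j|\chi(\OO_j)|$.
\end{theorem}

The oldest Birkhoff sections are those associated with geodesic divides on hyperbolic orbifolds.
Dehornoy and Liechti described their monodromies as products of two antitwists on a square-tiled surface~\cite{DL}.
They observed that the minimal stretch factors in genus one and two are realized in this way, proved a geometric upper bound for the stretch factor, and asked for lower bounds~\cite[Question~8.4]{DL}.

\begin{corollary}\label{C:divide}
Let~$\gamma$ be a geodesic divide on a closed orientable hyperbolic 2-orbifold~$\OO$. Suppose that its divide surface has genus~$g$ and consists of~$n$ squares. Then the stretch factor~$\lambda$ of the divide monodromy satisfies
\[\log\lambda\ge\sqrt{\frac{6|\chi(\OO)|}{n}}\qquad\text{and}\qquad\log\lambda\ge\frac1{\sqrt{70g}}.\]
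For $g\ge122$, it is not the minimal stretch factor in genus~$g$.
\end{corollary}

The proofs rest on one construction.
We regard~$M$ as the space of unstable segments in the orbit space, modulo the fundamental group.
Each segment carries a natural probability measure, and the contact form, or the boundary of the section, records how this measure changes when the segment slides in the stable direction.
The resulting map to a space of probability measures has a Jacobian which we bound by an explicit density. The integral of this density is exactly $h^2\,\Vol(M,\alpha)$, or $\kappa(S)(\log\lambda)^2$.

Estimating the simplicial volume through maps to probability measures is Gromov's smoothing method~\cite{Gromov}, and such maps are also central in~\cite{BCG}.
For skew flows, the space of segments is the space of triples considered by Thurston~\cite{ThurstonCircles}.
The piecewise linear structure that a Birkhoff section induces transversally to a weak foliation was studied by Ghys and by Hashiguchi, in connection with the discrete Godbillon--Vey invariant~\cite{Ghys,Hashiguchi}.

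Section~\ref{S:defi} collects the definitions and the known results that we use, and Section~\ref{S:measures} introduces the measures on segments.
Theorems~\ref{T:reeb} and~\ref{T:birkhoff} are proved in Section~\ref{S:map}, Theorem~\ref{T:graph} in Section~\ref{S:triangles}, and Corollary~\ref{C:divide} in Section~\ref{S:divides}.
We close with some questions.

\section{Definitions}\label{S:defi}

Throughout, $M$ is a closed connected orientable 3-manifold, $\Pi=\pi_1(M)$, and~$\varphi$ is a smooth Anosov flow on~$M$.

\subsection{The orbit space}
The \term{orbit space}~$\PP$ is the quotient of the universal cover~$\tM$ by the lifted flow.
It is a plane, and $\tM\to\PP$ is a principal $\R$-bundle~\cite{Barbot1,Fenley}. In particular,~$M$ is aspherical.
The weak unstable and weak stable foliations are of class~$C^1$~\cite{HK}. They project to two transverse foliations of~$\PP$ by lines, which we call \term{horizontal} and \term{vertical}, respectively.
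A horizontal and a vertical leaf meet at most once, and a leaf contains at most one lift of a periodic orbit.
A \term{rectangle} is a compact subset $I\times J$ of~$\PP$ on which the two foliations form a product.

\subsection{Birkhoff sections}
A \term{Birkhoff section} is a compact surface~$S$ immersed in~$M$, possibly disconnected, whose interior is embedded and transverse to~$\varphi$, whose boundary covers periodic orbits $\gamma_1,\dots,\gamma_l$, and which becomes a global section once these orbits are blown up.
The weak foliations cut out two foliations on the interior of~$S$. They carry transverse measures which the first-return map~$f$ multiplies by~$\lambda^{\pm1}$, where $\lambda>1$ is the \term{stretch factor}~\cite{Fried}.
The manifold $M^\circ=M\setminus\bigcup\gamma_i$ is the mapping torus of~$f$. We write $\xi\in\mathrm H^1(M^\circ;\Z)$ for the class dual to~$S$.

\begin{definition}
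The \term{multiplicity}~$m_i$ of~$\gamma_i$ is the number of times that~$\partial S$ covers it. Equivalently, it is the absolute value of~$\xi$ on a meridian of~$\gamma_i$.
Let~$2q_i$ be the total number of unstable prongs at the boundary components lying over~$\gamma_i$.
The \term{weight} of~$S$ is $\kappa(S)=\sum_im_iq_i$.
\end{definition}

The foliations have no singularity in the interior of~$S$, so the Euler--Poincar\'e formula gives $\sum q_i=|\chi(S)|$.
Hence $\kappa(S)=|\chi(S)|$ if~$S$ is embedded.

\subsection{Two settings}\label{S:settings}
We treat the two situations of the introduction together, and put
\[E=h^2\,\Vol(M,\alpha)\ \text{ in the \term{Reeb setting}},\qquad E=\kappa(S)(\log\lambda)^2\ \text{ in the \term{Birkhoff setting}}.\]
Lifting to a finite cover changes neither~$h$, nor~$\lambda$, nor the multiplicities. It therefore multiplies~$E$ by the degree, as it does~$\|M\|$.
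Unless stated otherwise, we assume from now on that both weak foliations are orientable.
Then~$\Pi$ preserves the notions of left, right, above and below in~$\PP$.

\subsection{Simplicial volume}
The \term{simplicial volume}~$\|M\|$ is the infimum of the $\ell^1$-norms of the real singular cycles representing~$[M]$.
By a \term{cocycle} we mean an alternating function $c:\Pi^4\to\R$, invariant under the diagonal action, whose coboundary vanishes.
Since~$M$ is aspherical, duality gives
\begin{equation}\label{E:dual}
\|M\|=\sup\{\langle c,[M]\rangle : c\text{ a cocycle with }\|c\|_\infty\le1\},
\end{equation}
see~\cite{Gromov}.
Let~$\Prob(\Pi)$ be the set of finitely supported probability measures on~$\Pi$, with the $\ell^1$-distance. We extend~$c$ multilinearly.

\begin{lemma}\label{L:integral}
Let~$N$ be a $C^1$ or piecewise linear manifold homeomorphic to~$M$.
Let $\Phi:\widetilde N\to\Prob(\Pi)$ be an equivariant, locally Lipschitz map which sends each compact set to a finite-dimensional simplex.
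Then every cocycle~$c$ satisfies
\[\langle c,[N]\rangle=\int_N6\,c(\Phi,\partial_1\Phi,\partial_2\Phi,\partial_3\Phi)\,dx_1\wedge dx_2\wedge dx_3.\]
\end{lemma}

\begin{proof}
The formula $\Omega_\nu(v_1,v_2,v_3)=6c(\nu,v_1,v_2,v_3)$ defines an invariant 3-form on~$\Prob(\Pi)$.
By the cocycle identity it does not depend on~$\nu$, so it is closed.
Its integral over the affine simplex with vertices $g_0,\dots,g_3$ is $c(g_0,\dots,g_3)$.
This proves the lemma for a map that is simplicial with respect to a $C^1$ or piecewise linear triangulation of~$N$.
The general case follows from Stokes' formula for Lipschitz maps, applied to the straight-line homotopy from~$\Phi$ to such a map.
\end{proof}

\subsection{Skew flows}\label{S:skew}
The flow is \term{skew} if~$\PP$ is homeomorphic to the strip $\{(u,y):y<u<y+1\}$ with its horizontal and vertical foliations.
Let $U(u)=u+1$.
The following facts are due to Barbot and Fenley~\cite{Barbot1,Fenley}, see also~\cite{BM}.
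\begin{itemize}
\item The coordinates can be chosen so that~$\Pi$ acts by $g(u,y)=(gu,gy)$, through an action on~$\R$ that commutes with~$U$. Without the orientability assumption,~$\Pi$ still acts on the line of vertical leaves, and it normalizes~$\langle U\rangle$.
\item The stabilizer of a point of~$\R$ is trivial or infinite cyclic.
\item If $g\ne1$ has a fixed point, then its fixed set consists of two $U$-orbits, one attracting and one repelling.
\end{itemize}
Moreover,~$\Pi$ is not virtually solvable, since the flow is not a suspension.

\section{Measures on unstable segments}\label{S:measures}

\subsection{The space of segments}
A \term{segment} is a compact interval~$[a,b]$, with $a<b$, in a horizontal leaf.
The set~$\Seg$ of all segments is a 3-manifold: those in the interior of a rectangle $I\times J$ are parametrized by the triples $(a,b,y)$ with $a<b$ in~$I$ and~$y$ in~$J$.

\begin{lemma}\label{L:segments}
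The space~$\Seg$ is equivariantly homeomorphic to~$\tM$.
\end{lemma}

\begin{proof}
Choose a Riemannian metric on~$M$ for which the length of strong unstable vectors increases strictly along the flow.
Send a point of~$\tM$ to the projection of the strong unstable arc of length one that leaves it towards the right.
Every segment lifts to a one-parameter family of strong unstable arcs, which are images of each other under the flow. Their lengths increase from~$0$ to~$\infty$.
So our map is a continuous bijection, and hence a homeomorphism by invariance of domain.
\end{proof}

\subsection{Curvature}
In both settings, each horizontal leaf has a natural measure up to scale. Sliding along vertical leaves distorts it in a controlled way.

\begin{proposition}\label{P:curvature}
Every horizontal leaf carries a nonatomic Radon measure of full support, defined up to a positive factor, and this family is $\Pi$-invariant.
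There is a $\Pi$-invariant signed Radon measure~$K$ on~$\PP$ with the following property.
Let $[u_0,u_1]\times J$ be a rectangle, and let~$\mu_y$ be the measure on $[u_0,u_1]$ given by the leaf at height~$y$. Then for $y_0<y_1$,
\begin{equation}\label{E:curvature}
\frac{d\mu_{y_1}}{d\mu_{y_0}}(u)=\mathrm{const}\cdot\exp K\big((u_0,u]\times(y_0,y_1]\big).
\end{equation}
In the Reeb setting, $K=\pm h\,|d\alpha|$.
In the Birkhoff setting,~$K$ is supported on the closed discrete set $\Gamma\subset\PP$ of lifts of boundary orbits, and $K(\{p\})=\pm m_i\log\lambda$ if~$p$ lies over~$\gamma_i$.
A generator of the stabilizer of such a point~$p$ multiplies the measure on its leaf by~$\lambda^{\pm q_i}$.
\end{proposition}

\begin{proof}
In the Reeb setting the flow preserves a volume, so it is transitive.
The strong unstable leaves therefore carry the Margulis measures~\cite{Margulis}.
These are nonatomic and of full support, and~$\varphi^\tau$ multiplies them by~$e^{h\tau}$.
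More generally, suppose that a holonomy along weak stable leaves sends each point~$v$ of a strong unstable arc to a point in the strong stable leaf of~$\varphi^{\tau(v)}(v)$. Then its Jacobian is~$e^{h\tau(v)}$.

Project these measures to~$\PP$. Lift the two horizontal sides of a rectangle to strong unstable arcs, and let~$\tau$ be the function associated with the holonomy between them.
The form~$\alpha$ vanishes along all strong leaves, measures time along orbits, and~$d\alpha$ descends to an area form on~$\PP$.
By Stokes' formula, $\tau(u)-\tau(u_0)$ is, up to a fixed sign, the area of $[u_0,u]\times[y_0,y_1]$. This is~\eqref{E:curvature}.

In the Birkhoff setting, the universal cover of $\PP\setminus\Gamma$ is the orbit space of the universal cover of~$M^\circ$. It is thus identified with the universal cover of a component of the interior of~$S$.
Its vertical foliation has an invariant transverse measure, which $g\in\pi_1(M^\circ)$ multiplies by~$\lambda^{\pm\xi(g)}$.
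This defines a measure up to scale on every horizontal leaf that misses~$\Gamma$, and~$\mu_y$ does not depend on~$y$ in a rectangle that misses~$\Gamma$.

Now let $p\in\Gamma$ lie over~$\gamma_i$. Consider two leaves passing just below and just above~$p$, and normalize their measures so that they agree to the left of~$p$.
To the right of~$p$, they differ by the factor associated with a meridian of~$\gamma_i$, which is~$\lambda^{\pm m_i}$.
We give the leaf through~$p$ the limit of the measures from above, and~\eqref{E:curvature} follows.
Finally, each of the two unstable half-leaves of~$\gamma_i$ is the mapping torus of a cyclic permutation of~$q_i$ prongs. So~$\xi$ takes the value~$\pm q_i$ on its core, which gives the last assertion.
\end{proof}

\begin{lemma}\label{L:complete}
Every horizontal half-leaf has infinite measure.
\end{lemma}

\begin{proof}
By~\eqref{E:curvature}, every point of~$\Seg$ has a neighbourhood and a constant $\delta>0$ with the following property: each segment~$x$ in the neighbourhood can be prolonged on either side by a segment of measure at least~$\delta\mu(x)$.
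Since $\Seg/\Pi$ is compact, one constant works for all segments. It remains to prolong repeatedly.
\end{proof}

\subsection{A measure of total mass~$E$}
For $p\in\PP$ and $\rho\in[0,1]$, we define a measure~$\mu_{p,\rho}$ on the horizontal leaf of~$p$.
In the Reeb setting, it is the measure of Proposition~\ref{P:curvature}, whatever the value of~$\rho$.
In the Birkhoff setting, we let~$\mu_{p,0}$ be the limit of the measures from below, and we multiply it by $e^{\rho K(\{p\})}$ to the right of~$p$.
Thus~$\rho$ interpolates between the limits from below and from above.

Let~$X$ be the space of quintuples $a<s<p<t<b$ of points on a common horizontal leaf.
The group~$\Pi$ acts freely and properly on~$X$ by Lemma~\ref{L:segments}. It preserves the measure
\begin{equation}\label{E:Z}
dZ=d|K|(p)\int_0^1\frac{6\,d\mu(a)\,d\mu(s)\,d\mu(t)\,d\mu(b)}{\mu([a,b])^4}\,d\rho,\qquad\mu=\mu_{p,\rho},
\end{equation}
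because the integrand does not depend on the scale of~$\mu$.
For any segment~$[u,v]$, Lemma~\ref{L:complete} gives
\begin{equation}\label{E:tails}
\iint_{a<u,\ b>v}\frac{6\,d\mu(a)\,d\mu(b)}{\mu([a,b])^4}=\frac1{\mu([u,v])^2}.
\end{equation}

\begin{proposition}\label{P:mass}
We have $Z(X/\Pi)=E$.
\end{proposition}

\begin{proof}
Integrate out~$a$ and~$b$ using~\eqref{E:tails}. With $w=\mu([s,t])$ and $\theta=\mu([s,p])/w\in(0,1)$, the remaining measure on the pairs~$(s,t)$ is
\[\frac{d\mu(s)\,d\mu(t)}{w^2}=d\theta\,\frac{dw}w.\]

In the Reeb setting, there is exactly one point of~$\tM$ over~$p$ at which the strong unstable lift of~$[s,t]$ has Margulis measure one.
This identifies the triples $(s,p,t)$ equivariantly with $\tM\times(0,1)$, and it turns $dw/w$ into~$h$ times the time along the orbit.
The total mass is therefore $h^2\int_M|\alpha\wedge d\alpha|$.

In the Birkhoff setting, choose one point~$p$ over each~$\gamma_i$.
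A generator of its stabilizer preserves~$\theta$ and translates~$\log w$ by $\pm q_i\log\lambda$.
So~$\gamma_i$ contributes $(m_i\log\lambda)(q_i\log\lambda)$.
\end{proof}

\section{The natural map and the proof of Theorems~\ref{T:reeb} and~\ref{T:birkhoff}}\label{S:map}

We have to show that $\|M\|\le E$.
Let $N=\Seg/\Pi$, which is homeomorphic to~$M$.

\subsection{Charts}
In every rectangle, we choose the horizontal coordinate~$u$ so that~$du$ is the measure on the bottom side.
In the Reeb setting, we let~$y$ be a $C^1$ coordinate transverse to the horizontal foliation.
In the Birkhoff setting, Proposition~\ref{P:curvature} applies equally to vertical leaves, and we let~$dy$ be the measure on the left side.

The changes of charts of~$\Seg$ have the form $(a,b,y)\mapsto(F(a),F(b),G(y))$.
By~\eqref{E:curvature}, they are~$C^1$ in the Reeb setting and piecewise linear in the Birkhoff setting.
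We equip~$N$ with this structure, which need not be the one coming from~$M$, and with a compatible metric.

\subsection{A Lipschitz family of probability measures}
We view a measure on a segment as a measure on the set of vertical leaves. Two such measures can then be compared in total variation.

Let $(\nu_x)_{x\in\Seg}$ be a family of probability measures, with~$\nu_x$ carried by~$x$.
We call a locally bi-Lipschitz chart $(a,b,y)$ \term{good} if~$a$ and~$b$ are the endpoints of the segment in some horizontal coordinate~$u$, and if
\[d\nu_x=\frac1w\,\one_{[a,b]}(u)\,e^{\psi(u,y)}\,du,\qquad w=\int_a^be^{\psi(u,y)}du.\]
Here we ask that~$\psi$ be bounded, piecewise continuous in~$u$, and differentiable in~$y$ with bounded derivative~$\dot\psi$.
In a good chart we consider the density
\begin{equation}\label{E:J}
D=\frac{6\,e^{\psi(a,y)+\psi(b,y)}}{w^2}\left(\iint_{s<t}|\dot\psi(t,y)-\dot\psi(s,y)|\,d\nu_x(s)\,d\nu_x(t)\right)da\,db\,dy.
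\end{equation}

\begin{lemma}\label{L:family}
There is an equivariant family~$(\nu_x)$, locally Lipschitz in total variation, and a collection of good charts covering almost all of~$N$, whose densities define a measure of total mass~$E$.
\end{lemma}

\begin{proof}
Let~$\nu^0_x$ be the normalized restriction to~$x$ of the measure of its leaf.

In the Reeb setting we take $\nu=\nu^0$.
By~\eqref{E:curvature}, every rectangle gives a good chart, with $\psi(u,y)=K((u_0,u]\times(y_0,y])$.
Indeed, the foliations are~$C^1$, so~$\dot\psi$ exists and is continuous. In particular~$\nu$ is locally Lipschitz.
We have $|\dot\psi(t,y)-\dot\psi(s,y)|\,dy=|K|((s,t]\times dy)$.
Comparing~\eqref{E:J} with~\eqref{E:Z}, we see that~$D$ is the image of~$Z$ under $(a,s,p,t,b)\mapsto[a,b]$. Proposition~\ref{P:mass} concludes.

In the Birkhoff setting, for $p\in\Gamma$, let~$A_p$ be the set of segments that contain~$p$, possibly as an endpoint.
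These sets are closed, pairwise disjoint and locally finite.
Away from them,~$\nu^0$ is locally independent of~$y$. It jumps across~$A_p$, and we now spread out this jump.

Let $k=K(\{p\})$, and let~$g$ generate the stabilizer of~$p$.
Parametrize the horizontal leaf of~$p$ by~$\mu_{p,0}$ and its vertical leaf by the vertical measure, with~$p$ at the origin.
This gives coordinates $(a,b,y)$ on a $g$-invariant open neighbourhood~$W_p$ of~$A_p$, in which
\[A_p=\{a\le0\le b,\ y=0\},\qquad g(a,b,y)=(\Lambda a,\Lambda b,\Lambda^{-1}y),\]
where $\Lambda=\lambda^{\pm q_i}$. In particular, $A_p/\langle g\rangle$ is compact.
We choose the~$W_p$ equivariantly and pairwise disjoint. We also choose them so small that on~$W_p$, the measure~$\nu^0_x$ is the normalized restriction of~$du$ if $y<0$, and of $\exp(k\one_{u>0})\,du$ if $y\ge0$.

The function $y(b-a)$ is $g$-invariant. Hence, for a sufficiently small $\varepsilon>0$, the slab
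\[B_p=\{a\le0\le b,\ 0\le y(b-a)\le\varepsilon\}\]
lies in~$W_p$ and is compact modulo~$g$.
On~$W_p$, let~$\rho(x)$ be the number $y(b-a)/\varepsilon$ truncated to~$[0,1]$. Let~$\nu_x$ be the normalized restriction to~$x$ of $\exp(\rho(x)k\one_{u>0})\,du$.
This agrees with~$\nu_x^0$ outside~$B_p$, so we can put $\nu=\nu^0$ outside the slabs.
The resulting family is equivariant and locally Lipschitz.

Outside the slabs, we have good charts with $\dot\psi=0$.
In the interior of~$B_p$, the chart $(a,b,\rho)$ is good, with $\psi=\rho k\one_{u>0}$.
There $|\dot\psi(t)-\dot\psi(s)|$ equals~$|k|$ if $s<0<t$, and it vanishes if~$s$ and~$t$ have the same sign.
The integral of~$D$ over $B_p/\langle g\rangle$ is thus the contribution of~$p$ to $Z(X/\Pi)$, and Proposition~\ref{P:mass} concludes again.
\end{proof}

\subsection{From stable leaves to the fundamental group}
To apply Lemma~\ref{L:integral}, we turn a vertical leaf into a probability measure on~$\Pi$ by averaging along a long piece of orbit.
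The result depends only slightly on the orbit chosen in the leaf.

\begin{lemma}\label{L:kernel}
For every $T\ge1$ there is a continuous equivariant map $(x,u)\mapsto P(x,u)\in\Prob(\Pi)$, defined when the vertical leaf~$u$ meets the segment~$x$, with the following properties.
It is locally Lipschitz in~$x$ with constant~$O(1/T)$, uniformly in~$x$ and~$u$. When~$x$ stays in a compact set, it takes values in a finite-dimensional simplex.
\end{lemma}

\begin{proof}
A smooth equivariant partition of unity with compact supports defines an equivariant Lipschitz map $\beta:\tM\to\Prob(\Pi)$. Put
\[\beta_T(v)=\frac1T\int_0^T\beta(\varphi^\tau v)\,d\tau.\]
Suppose that~$v$ and~$v'$ lie at bounded distance in a weak stable leaf.
After a bounded shift of time, their forward orbits approach each other exponentially fast. Hence $\|\beta_T(v)-\beta_T(v')\|=O(1/T)$.

Let~$(\zeta_i)$ be a Lipschitz partition of unity on~$\Seg$ consisting of the $\Pi$-translates of finitely many functions, where~$\zeta_i$ has compact support in the chart of a rectangle~$R_i$.
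Lift the bottom sides of the~$R_i$ continuously and equivariantly to~$\tM$, and let~$\sigma_i(u)$ be the point of the lift that lies on the leaf~$u$. Define
\[P(x,u)=\sum_i\zeta_i(x)\,\beta_T(\sigma_i(u)).\]
Suppose that~$x$ lies in the supports of~$\zeta_i$ and~$\zeta_j$, and that~$u$ meets~$x$. Then~$\sigma_i(u)$ and~$\sigma_j(u)$ lie in the same weak stable leaf, at a distance which is uniformly bounded by compactness.
As $\sum\zeta_i=1$, the Lipschitz estimate follows.
\end{proof}

\subsection{The Jacobian}

\begin{proof}[Proof of Theorems~\ref{T:reeb} and~\ref{T:birkhoff}]
Fix the family~$\nu$ of Lemma~\ref{L:family} and a cocycle~$c$ with $\|c\|_\infty\le1$. For $T\ge1$, the map
\[\Phi(x)=\int P(x,u)\,d\nu_x(u)\]
satisfies the hypotheses of Lemma~\ref{L:integral}, with a Lipschitz constant independent of~$T$.
We differentiate it in a good chart, writing~$P(u)$ for~$P(x,u)$. At almost every point, Lemma~\ref{L:kernel} gives
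\begin{align*}
\partial_a\Phi&=\frac{e^{\psi(a,y)}}w\big(\Phi-P(a)\big)+O(1/T),\\
\partial_b\Phi&=\frac{e^{\psi(b,y)}}w\big(P(b)-\Phi\big)+O(1/T),\\
\partial_y\Phi&=\int\dot\psi(t,y)P(t)\,d\nu_x(t)-\Big(\int\dot\psi\,d\nu_x\Big)\Phi+O(1/T).
\end{align*}
Since~$c$ is alternating, the multiples of~$\Phi$ do not contribute to $c(\Phi,\partial_a\Phi,\partial_b\Phi,\partial_y\Phi)$. Up to an error~$O(1/T)$, this quantity equals
\[-\frac{e^{\psi(a,y)+\psi(b,y)}}{w^2}\iint\dot\psi(t,y)\,c\big(P(s),P(a),P(b),P(t)\big)\,d\nu_x(s)\,d\nu_x(t).\]
The value of~$c$ here is antisymmetric in~$s$ and~$t$. We may therefore integrate over $s<t$ only, provided we replace~$\dot\psi(t,y)$ with $\dot\psi(t,y)-\dot\psi(s,y)$.
Moreover $|c|\le1$ on quadruples of probability measures. Hence
\[6\,|c(\Phi,\partial_a\Phi,\partial_b\Phi,\partial_y\Phi)|\,da\,db\,dy\le D+O(1/T),\]
where the error is uniform with respect to the volume of the compact manifold~$N$.
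Lemmas~\ref{L:integral} and~\ref{L:family} yield $|\langle c,[M]\rangle|\le E+O(1/T)$.
We let~$T$ tend to infinity and conclude with~\eqref{E:dual}.
\end{proof}

\section{Ideal triangles and the proof of Theorem~\ref{T:graph}}\label{S:triangles}

In this section the flow is skew, and we use the coordinates of Section~\ref{S:skew}.
The horizontal leaf at height~$y$ is the interval $(y,y+1)$, and $\Seg=\{y<a<b<y+1\}$.
We bound $E=Z(X/\Pi)$ from below by finding disjoint subsets of~$X$ of mass at least one.

\subsection{The mass of a triangle}
A \term{triangle} is a set of three points of the circle~$\R/\Z$, viewed as an ideal triangle in the disc.
Two triangles are \term{unlinked} if their interiors are disjoint.
A \term{marking} of a triangle is a triple $\mathbf x=(x_1,x_2,x_3)$ of lifts of its vertices with $x_1<x_2<x_3<x_1+1$. We associate with it the set
\[X(\mathbf x)=\{(a,s,p,t,b)\in X: a<x_1<s<x_2<t<x_3<b\}.\]

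\begin{lemma}\label{L:one}
Every marking satisfies $Z(X(\mathbf x))\ge1$.
\end{lemma}

\begin{proof}
The leaves containing~$[x_1,x_3]$ are those at a height $y\in(x_3-1,x_1)$.
For a measure~$\mu$ on such a leaf, put $Q=\mu([x_2,x_3])/\mu([x_1,x_3])$.
If $d\mu=e^\psi du$ depends on a parameter, then
\[\dot Q=\frac1{\mu([x_1,x_3])^2}\int_{x_1}^{x_2}\!\!\int_{x_2}^{x_3}\big(\dot\psi(t)-\dot\psi(s)\big)\,d\mu(t)\,d\mu(s).\]
In the Reeb setting, we use the parameter~$y$.
In the Birkhoff setting,~$Q$ is a step function of~$y$, and we use the parameter~$\rho$ at each jump.
In both cases,~\eqref{E:Z} and~\eqref{E:tails} show that the total variation of~$Q$ on $(x_3-1,x_1)$ is at most~$Z(X(\mathbf x))$.

Let~$y$ increase to~$x_1$. On every interval $[x',x_3]$ with $x_1<x'<x_2$, the suitably normalized measures~$\mu_y$ converge. Up to a bounded density, the limit is the measure of the leaf $(x_1,x_1+1)$.
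By Lemma~\ref{L:complete}, it gives infinite mass to $(x_1,x_2]$. Hence~$Q$ tends to~$0$.
In the same way,~$Q$ tends to~$1$ when~$y$ decreases to~$x_3-1$. So the total variation is at least one.
\end{proof}

\begin{proposition}\label{P:count}
For any $\Pi$-invariant family of pairwise unlinked triangles, the number of $\Pi$-orbits of markings is at most~$E$.
\end{proposition}

\begin{proof}
Suppose that $(a,s,p,t,b)$ lies in both~$X(\mathbf x)$ and~$X(\mathbf x')$.
As $b<a+1$, the intervals $(a,s)$, $(s,t)$ and $(t,b)$ project to three disjoint arcs of the circle. Each of these arcs contains one vertex of each triangle.
Such triangles are not unlinked, so they are equal, and then $\mathbf x=\mathbf x'$.

The sets~$X(\mathbf x)$ are therefore pairwise disjoint.
The group~$\Pi$ acts freely on markings, since no nontrivial element fixes three points that are distinct modulo~$U$.
Choosing one marking in each orbit, we obtain disjoint subsets of~$X/\Pi$, each of mass at least one.
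\end{proof}

\subsection{The triangles of a Seifert piece}
Let~$M$ be as in Theorem~\ref{T:graph}.
It has a finite cover whose weak foliations are orientable and whose pieces are circle bundles over orientable surfaces of negative Euler characteristic. In addition, the two fibres adjacent to each decomposing torus are independent in its fundamental group; see for example~\cite{KL}.
We work in this cover until the last step of the proof.

Let~$v$ be a vertex of the Bass--Serre tree of the decomposition.
Its stabilizer~$G_v$ has a central element~$z_v$, the fibre. The quotient $F_v=G_v/\langle z_v\rangle$ is the fundamental group of the base surface~$\Sigma_v$.
The next two lemmas reflect Barbot's description of skew flows on graph manifolds~\cite{Barbot3}. We prove them directly, in the form we need.

\begin{lemma}\label{L:piece}
The translation number of~$z_v$ is a nonzero integer~$k_v$. The closed set $L_v=\{u\in\R:z_vu=u+k_v\}$ has infinite image in the circle.
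This image contains the vertices of a $G_v$-invariant family of pairwise unlinked triangles with exactly $6|k_v||\chi(\Sigma_v)|$ orbits of markings under~$G_v$.
\end{lemma}

\begin{proof}
We omit the index~$v$.
The group~$G$ preserves no nonempty closed discrete subset of~$\R$. Otherwise it would map to~$\Z$ with cyclic kernel, whereas it is not solvable.
In particular,~$z$ has no fixed point, and~$G$ has no finite orbit on the circle.

As~$G$ is not abelian, H\"older's theorem provides a nontrivial $g\in G$ with a fixed point.
The attracting fixed points of~$g$ form one $U$-orbit, which~$z$ preserves.
So~$z$ translates it by a nonzero integer~$k$. Thus~$L$ is nonempty, and it is invariant under~$G$ and~$U$.

Let~$C$ be a minimal nonempty closed $G$-invariant subset of~$L/\Z$. It is infinite, so it is either the circle or a Cantor set.
Collapsing the closure of each of its gaps yields a circle~$C'$ on which~$F$ acts minimally.

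This action is properly discontinuous on triples of distinct points.
Indeed, a compact set of such triples in~$C'$ pulls back to a compact set of distinct triples in~$C$. Up to permutations, the latter is the image of a compact set $Y\subset\Seg$ of triples in~$L$.
Suppose that an element of~$F$ does not displace the original set from itself. Since $z=U^k$ on~$L$, this element has a lift $g\in G$ such that~$gY$ meets~$U^jY$ for some $0\le j<|k|$.
By Lemma~\ref{L:segments}, there are only finitely many such~$g$.

By the convergence group theorem~\cite{Tukia,Gabai,CJ}, the action of the torsion-free group~$F$ on~$C'$ is conjugate to that of a Fuchsian group.
This group is finitely generated and its limit set is the whole circle, so it is a lattice.
The quotient surface has a geodesic lamination whose complement consists of $2|\chi(\Sigma)|$ ideal triangles.
Their lifts are pairwise unlinked, and~$F$ permutes them freely.
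We transport them to~$C$ by sending each collapsed gap to its left endpoint, which is equivariant and preserves the cyclic order.
The markings of one triangle form a sequence indexed by~$\Z$, which~$z$ shifts by~$3k$. Hence there are $3|k|\cdot2|\chi(\Sigma)|$ orbits.
\end{proof}

\begin{lemma}\label{L:unlinked}
For $v\ne v'$, there is a chord of the disc that has $L_v/\Z$ on one of its closed sides and $L_{v'}/\Z$ on the other.
\end{lemma}

\begin{proof}
Suppose first that~$v$ and~$v'$ span an edge, and write $z,k,L$ and $z',k',L'$ for their data.
The fibres~$z$ and~$z'$ commute and are independent. So $g=z^{k'}z'^{-k}$ is nontrivial and has translation number zero. It therefore has fixed points.
Both fibres preserve each of the two $U$-orbits of fixed points of~$g$. These points thus lie in $L\cap L'$. They define a chord.

Let $\omega=(z'U^{-k'})^{-k}$. This increasing homeomorphism coincides with~$g$ on~$L$, and with the identity on~$L'$.
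Suppose that a component of the complement of the fixed set of~$g$ contains points $u\in L$ and $u'\in L'$.
After inverting~$g$ and~$\omega$ if necessary, we have $g^ju\le u'<g^{j+1}u$ for some~$j$.
Applying~$\omega$ to the first inequality gives $g^{j+1}u\le u'$, a contradiction.
Hence one of the two open arcs bounded by the chord is a gap of~$L/\Z$, and the other is a gap of~$L'/\Z$.

Two distinct edges at~$v$ give distinct gaps of~$L_v/\Z$.
Otherwise the two elements~$g$ would have a common fixed point, and hence a common nontrivial power.
But the two edge groups intersect in~$\langle z_v\rangle$, which acts freely on~$\R$.

Now let $v=v_0,\dots,v_l=v'$ be a geodesic in the tree. Let~$I_j$ be the gap of $L_{v_j}/\Z$ given by the edge towards~$v_{j+1}$.
The gap~$I_{j+1}$ is disjoint from the open arc opposite to~$I_j$, so $I_{j+1}\subset\overline{I_j}$.
Thus $L_{v'}/\Z\subset\overline{I_{l-1}}\subset\overline{I_0}$, and the chord of the first edge has the required property.
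\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:graph}]
Choose the families of Lemma~\ref{L:piece} equivariantly in~$v$.
By Lemma~\ref{L:unlinked}, triangles belonging to distinct vertices are unlinked, and in particular distinct.
In the finite cover, Proposition~\ref{P:count} therefore gives
\[E\ge6\sum|k_v||\chi(\Sigma_v)|,\]
where the sum runs over the pieces.

We return to the original manifold. Suppose that the piece of~$v$ covers the Seifert piece with base~$\OO_j$, with degree~$d_1$ on the regular fibre and~$d_2$ on the base.
Then $z_v=z^{d_1}$, where~$z$ is a regular fibre downstairs.
The element~$z$ has no fixed point on~$\R$, so it preserves the orientation and commutes with~$U$.
It also commutes with~$G_v$, whose elements conjugate it to~$z^{\pm1}$ and commute with~$z^{d_1}$.
As in Lemma~\ref{L:piece}, its translation number is a nonzero integer. Hence $|k_v|\ge d_1$, and
\[|k_v||\chi(\Sigma_v)|\ge d_1d_2\,|\chi(\OO_j)|.\]
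For each~$j$, the numbers~$d_1d_2$ add up to the degree of the cover. Dividing by this degree finishes the proof.
\end{proof}

\section{Stretch factors of divide monodromies}\label{S:divides}

Let~$\gamma$ be a geodesic divide on~$\OO$.
Its divide surface~$S_\gamma$ is a Birkhoff section of the geodesic flow on~$\mathrm T^1\OO$ with all multiplicities equal to one. It is tiled by $n=|\chi(S_\gamma)|$ squares, and the first-return map is the divide monodromy~$f_\gamma$~\cite{DL}.

\begin{proof}[Proof of Corollary~\ref{C:divide}]
The geodesic flow is skew and~$\mathrm T^1\OO$ is a Seifert manifold with base~$\OO$. So Theorem~\ref{T:graph} gives $n(\log\lambda)^2\ge6|\chi(\OO)|$, which is the first inequality.
As $|\chi(\OO)|\ge1/42$, we get $n(\log\lambda)^2\ge1/7$.

The second inequality is clear if $\lambda>2$. It therefore suffices to show that $n\le10g$ when $\lambda\le2$.
Collapse each boundary component of~$S_\gamma$ to a point. This point is fixed and has~$2q_i$ prongs, where
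\[\sum q_i=n\qquad\text{and}\qquad\sum(q_i-1)=2g-2.\]
Let~$n_1$ be the number of these points with $q_i=1$, and let~$n_2$ be the number of the others.
Then $n_2\le2g-2$ and $n\le n_1+4g-4$.

The map~$f_\gamma$ preserves an orientation of each of its foliations. So every two-pronged fixed point has index~$-1$, while the~$n_2$ others have index at most one.
The eigenvalues of~$f_\gamma$ on the first homology of the closed surface have modulus at most~$\lambda$.
The Lefschetz formula now gives $2-2g\lambda\le n_2-n_1$. Hence $n_1\le2g+2g\lambda\le6g$, and $n\le10g$.

Finally, Hironaka and Kin constructed pseudo-Anosov maps in every genus $g\ge2$ with $\log\lambda\le\log(2+\sqrt3)/g$~\cite{HironakaKin}.
This is smaller than $1/\sqrt{70g}$ as soon as $g>70\log^2(2+\sqrt3)=121.4\dots$
\end{proof}

\section{Questions}

In Section~\ref{S:map} we bound the cocycle by its supremum. For a hyperbolic manifold, this amounts to treating every tetrahedron as if it were regular and ideal.

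\begin{question}
What is the supremum of $\|M\|/(h^2\,\Vol(M,\alpha))$ over all Anosov Reeb flows in dimension three?
\end{question}

Every skew Anosov flow is orbit equivalent to an Anosov Reeb flow~\cite{Marty}. The infimum of $h^2\,\Vol$ over these representatives is an invariant of the orbit equivalence class, which our theorems bound from below.

\begin{question}
Is this invariant comparable, up to universal constants, to a combinatorial complexity of the flow?
\end{question}

Our use of segments relies on the strong unstable leaves being lines.

\begin{question}
Is there a constant~$C_n$ such that $\|M\|\le C_nh^{n+1}\Vol(M,\alpha)$ for every Anosov Reeb flow in dimension~$2n+1$?
\end{question}

\end{document}
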